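\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{pro}[teo]{Proposition}
\theoremstyle{definition}
\newtheorem{fed}[teo]{Definition}
\newtheorem{rem}[teo]{Remark}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\la{\lambda}
\def\La{\Lambda}
\def\W{\Omega}
\def\eps{\varepsilon}
\def\fii{\varphi}
\newcommand{\pint}[1]{\langle #1\rangle}

\begin{document}

\title[]{A bounded set and a singular measure with no Schauder basis of exponentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Square integrable functions on a bounded set, or with respect to a singular measure on the circle, have Fourier expansions in redundant systems of exponentials. We show that the redundancy cannot always be removed. Our main result is a bounded open set $S\subset\R$ such that no system of exponentials is both complete and uniformly minimal in $L^2(S)$. In particular, $L^2(S)$ has no Schauder basis of exponentials, in any order. This strengthens the theorem of Kozma, Nitzan and Olevskii on a set with no Riesz basis. We also obtain a simply connected plane domain with this property, a version for complex frequencies, and a singular continuous example. The main tool is an inequality for the reproducing kernels of spaces of exponential sums.

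\medskip
\noindent\textbf{Keywords:} Fourier expansions; Schauder bases; uniform minimality; reproducing kernels; singular measures\\
\textbf{AMS Mathematics Subject Classification:} 42C15, 42A65, 46B15
\end{abstract}

\tableofcontents

\section{Introduction}

Consider a finite positive measure $\mu$ on $\R^D$, and write $e_\la(x)=e^{2\pi i\la\cdot x}$ and $E(\La)=\{e_\la\}_{\la\in\La}$. The system $E(\La)$ is a \textbf{Schauder basis} of $L^2(\mu)$ if, for some enumeration of $\La$, each $f$ has exactly one norm convergent expansion $f=\sum_n c_ne_{\la_n}$. It is a \textbf{Riesz basis} if these series converge unconditionally. It is \textbf{uniformly minimal with constant $M$} if all finite sums satisfy
\begin{equation}\label{um}
\max_\la|c_\la|\leq M\Big\|\sum_\la c_\la e_\la\Big\|_{L^2(\mu)}.
\end{equation}
By Banach's theorem on coefficient functionals, a Schauder basis of exponentials is complete and uniformly minimal. These last two properties involve no ordering and no convergence, so they are a very weak form of non-redundancy.

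\medskip

If $\mu$ is discrete with infinitely many atoms, the exponentials form a relatively compact subset of $L^2(\mu)$, and no infinite system is uniformly minimal. The interesting measures are the continuous ones.

\medskip

Suppose first that $\mu$ is Lebesgue measure on a set $\W$ of finite measure. Frames of exponentials always exist \cite{NOU}. Riesz bases exist for finite unions of intervals \cite{KN} and for bounded multi-tiles \cite{GL,AAC}. Whether they exist for every bounded set was a long-standing question, which Kozma, Nitzan and Olevskii answered negatively in \cite{KNO}. Their theorem concerns unconditional expansions. As far as we know, it remained open whether every bounded set has a Schauder basis of exponentials, or at least a complete and uniformly minimal system.

\medskip

Suppose next that $\mu$ is singular. Some Cantor measures have orthonormal bases of exponentials \cite{JP}, while the middle-third one has recently been shown to have no Fourier frame \cite{DLT,FSW}. Nevertheless, for every singular $\mu$ on $[0,1)$ the Kaczmarz algorithm expands each $f\in L^2(\mu)$ in a series $\sum_{n\geq0}\pint{f,g_n}e_n$ \cite{KM,HW}. Antezana and Garc\'ia \cite{AG} identified the $g_n$ with boundary values of functions in a model space, and they point out that these expansions are highly redundant. One would like to know whether a better choice of frequencies can always make the coefficients unique.

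\medskip

We answer both questions in the negative. Our main result, Theorem \ref{main}, gives a bounded open set $S\subset\R$ such that \emph{no system of exponentials is complete and uniformly minimal in $L^2(S)$}. It also gives such sets in every dimension. Theorem \ref{complex} shows that complex frequencies do not help. Theorem \ref{singular} gives a singular continuous measure with the same property.

\medskip

The proof of the main result uses the reproducing kernel $k(x,y)$ of a space of exponential sums in $L^2(\W)$. When $\W$ is translated, it gains a region $a$ and loses a region $a'$. We show that, if the frequencies have critical density, $|k|^2$ must carry a definite mass on $a\times a'$ or on the corresponding product for the opposite translation. Uniform minimality bounds the total mass. We then construct a set with very many translations whose products $a\times a'$ are disjoint. The model is a high-dimensional simplex, which can be moved so that it grows at any one facet and shrinks at any other.

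Comparing a set with its translates is not a new idea. It was used against Riesz bases in \cite{KNO} and, as we recall it, in recent work of Ortega-Cerd\`a on balls and triangles. The dimension counts go back to Landau \cite{L}; see \cite{OU} for their use with uniformly minimal systems. We believe that the kernel inequality and the simplex construction are new. No result of these works is used in the proofs.

\medskip

Section 2 collects the elementary facts that we need. Section 3 treats singular measures first and bounded sets afterwards, with the longer proofs at the end.

\section{Preliminaries on systems of exponentials}

We write $|A|$ for Lebesgue measure, $\|\cdot\|_A$ for the norm of $L^2(A)$, $U=(0,1)^D$ and $Q_R=[-R/2,R/2]^D$. The \textbf{upper density} of $\La\subset\R^D$ is
$$
\mathcal D^+(\La)=\limsup_{R\to\infty}\ \sup_{t\in\R^D}\frac{\#(\La\cap(Q_R+t))}{R^D}.
$$
Throughout, $\W\subset\R^D$ is a nonempty bounded open set with $|\partial\W|=0$.

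If $E(\La)$ satisfies \eqref{um} in $L^2(\W)$, then $1/M\leq\|e_\la-e_{\la'}\|_\W\leq C_\W|\la-\la'|$ for distinct $\la,\la'\in\La$. Thus $\La$ is separated. In particular $\mathcal D^+(\La)$ is bounded in terms of $M$ and $\W$, and we have the classical Bessel inequality
\begin{equation}\label{bessel}
\Big\|\sum c_\la e_\la\Big\|_U^2\leq B\sum|c_\la|^2,\qquad B=B(M,\W).
\end{equation}

\begin{lem}\label{l1}
If $E(\La)$ is complete in $L^2(\mu)$ and satisfies \eqref{um}, then
$$
\|f\|\leq M\sum_{\la\in\La}|\pint{f,e_\la}|\qquad(f\in L^2(\mu)).
$$
\end{lem}

\begin{proof}
By \eqref{um} there is a biorthogonal system $\{g_\la\}$ with $\|g_\la\|\leq M$. If the sum is finite, then $f-\sum\pint{f,e_\la}g_\la$ is well defined and orthogonal to $E(\La)$. Hence it is zero.
\end{proof}

\begin{lem}\label{density}
If $E(\La)$ is complete and uniformly minimal in $L^2(\W)$, then $\#(\La\cap Q_R)\geq(|\W|-o(1))R^D$ as $R\to\infty$.
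\end{lem}

\begin{proof}
Fix $\eps>0$. Take finitely many disjoint closed cubes $C_i\subset\W$, of sides $l_i$ and total volume greater than $|\W|-\eps$. Take $\fii_i\in C_c^\infty(\W)$ with disjoint supports and $\fii_i=1$ on $C_i$. Let $G$ be the span of the functions $\fii_ie_t$ with $t\in l_i^{-1}\Z^D\cap Q_{(1-\eps)R}$. By orthogonality on the $C_i$, the coefficients of $f\in G$ are $O(\|f\|_\W)$, and
$$
\dim G\geq\big((1-\eps)^D(|\W|-\eps)-o(1)\big)R^D.
$$
The $\widehat\fii_i$ decay rapidly and $\La$ is separated. So $\sum_{\la\notin Q_R}|\pint{f,e_\la}|=o(1)\|f\|_\W$, uniformly for $f\in G$. By Lemma \ref{l1}, for large $R$ no nonzero $f\in G$ is orthogonal to $E(\La\cap Q_R)$. Therefore $\#(\La\cap Q_R)\geq\dim G$.
\end{proof}

In the next lemma, and in the subsection that follows, frequencies may be complex.

\begin{lem}\label{rank}
Let $K\subset\R^D$ be compact, $Y\geq0$ and $\eps>0$. For all large $R$ there is a subspace $W\subset L^2(K)$ with $\dim W\leq(|K|+\eps)R^D$ such that $\operatorname{dist}(e_\la,W)\leq R^{-4D}$ whenever $\operatorname{Re}\la\in Q_R$ and $|\operatorname{Im}\la|\leq Y$.
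\end{lem}

\begin{proof}
Cover $K$ by finitely many open cubes $C_i$, of sides $l_i$ and total volume less than $|K|+\eps/2$. Take $\fii_i\in C_c^\infty(C_i)$ with $\sum\fii_i=1$ on $K$. The Fourier coefficient of $\fii_ie_\la$ on $C_i$ at the frequency $t\in l_i^{-1}\Z^D$ decays faster than any power of $|t-\operatorname{Re}\la|$, uniformly for $|\operatorname{Im}\la|\leq Y$. So we may take for $W$ the span of the functions $1_{C_i}e_t$ with $t\in l_i^{-1}\Z^D\cap Q_{(1+\eps')R}$, where $\eps'>0$ is small.
\end{proof}

\subsection{Reproducing kernels}

For a finite set $F\subset\C^D$, let $V_F$ be the span of $E(F)$. If $\{p_j\}$ is an orthonormal basis of $V_F$ in $L^2(\W)$, the \textbf{reproducing kernel}
$$
k_F(x,y)=\sum_jp_j(x)\overline{p_j(y)}
$$
is defined for all $x,y\in\R^D$. For $p\in V_F$ and every $x\in\R^D$,
\begin{equation}\label{repro}
p(x)=\int_\W p(y)k_F(x,y)\,dy,\qquad \int_\W|k_F(x,y)|^2\,dy=k_F(x,x).
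\end{equation}
Since $V_F$ is translation invariant, its kernel with respect to $L^2(\W+h)$ is $k_F(x-h,y-h)$.

Suppose that $E(F)$ satisfies \eqref{um} in $L^2(\W)$, as well as \eqref{bessel}. Let $c_\la(p)$ denote the coefficient of $e_\la$ in $p$. Then $\sum_j|c_\la(p_j)|^2$ is the squared norm of the functional $c_\la$, so it is at most $M^2$. Hence
\begin{equation}\label{trace}
\int_Uk_F(x,x)\,dx=\sum_j\|p_j\|_U^2\leq B\sum_{\la\in F}\sum_j|c_\la(p_j)|^2\leq BM^2\,\#F.
\end{equation}

\section{Main results}

\subsection{Singular measures}

\begin{teo}\label{singular}
There is a singular continuous probability measure $\mu$ on $[0,1)$ such that no system $E(\La)$, $\La\subset\R$, is complete and uniformly minimal in $L^2(\mu)$.
\end{teo}

\begin{proof}
Put $a_j=2^{-j^3}$. For $n\geq1$ choose $j_n\geq1$ with $\sum_{j\geq j_n}2\cdot4^{nj}a_j\leq2^{-n-3}$. Let $\rho_n$ be the law of $\sum_{j\geq j_n}a_j\xi_j$, where the $\xi_j$ are independent and $\xi_j$ is a sum of $2\cdot4^{nj}$ independent random signs.

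An atom of $\rho_n$ is no heavier than the heaviest atom of any $\xi_j$, so $\rho_n$ is continuous. For large $J$ its support is covered by $2^{O_n(J^2)}$ intervals of length $2^{-J^3}$, so $\rho_n$ is singular. With $s_j(u)=\sin^2(2\pi a_ju)$ we have $\widehat\rho_n=\prod_{j\geq j_n}(1-s_j)^{4^{nj}}\geq0$, and therefore
\begin{equation}\label{rhohat}
1-\sum_{j\geq1}4^{nj}s_j\ \leq\ \widehat\rho_n\ \leq\ \exp\Big(-\sum_{j\geq j_n}4^{nj}s_j\Big).
\end{equation}
Define
$$
\sigma_n(u)=\sum_{m=1}^n\big(1-\cos(2\pi2^{-m}u)\big)+\sum_{j\geq1}4^{nj}s_j(u).
$$
We claim that there is a constant $A_n$, depending only on $n$, such that
\begin{equation}\label{claim}
\sigma_n(\la-\la')\geq n^{-2}\text{ for all distinct }\la,\la'\in\La
\quad\Longrightarrow\quad\sum_{\la\in\La}\widehat\rho_{n+1}(\la)\leq A_n.
\end{equation}

For $t\geq1$, let $\La_t$ consist of those $\la\in\La$ with $\sum_{j\geq j_{n+1}}4^{(n+1)j}s_j(\la)\leq t$. Let $J$ be the least integer with $J\geq j_{n+1}$ and $4^J\geq8n^2t$. Since $s_j(\la-\la')\leq2s_j(\la)+2s_j(\la')$, any two points of $\La_t$ satisfy
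$$
\sum_{j>J}4^{nj}s_j(\la-\la')\leq4^{-J}\cdot4t\leq\frac1{2n^2}.
$$
If the points are distinct, the remaining terms of $\sigma_n(\la-\la')$ add up to at least $1/(2n^2)$. Hence the vectors $\big((2^{-m}\la)_{m\leq n},(a_j\la)_{j\leq J}\big)$, $\la\in\La_t$, are $2^{-nJ}/C_n$-separated in $(\R/\Z)^{n+J}$. As $J=O_n(\log 2t)$, this gives $\#\La_t\leq\exp(C_n'\log^22t)$. By \eqref{rhohat}, the sum in \eqref{claim} is at most $\sum_{t=1}^\infty e^{1-t}\#\La_t$, and the claim follows.

Now set $c_1=1/2$ and $c_{n+1}=\min\{2^{-n-1},(nA_n)^{-2}\}$. Let $\mu=\sum_nc_n\widetilde\rho_n$, where $\widetilde\rho_n$ is $\rho_n$ translated by $2^{-n}$. These translates have disjoint supports in $(0,1)$. The normalization of the total mass plays no role.

Suppose that $E(\La)$ is complete in $L^2(\mu)$ and satisfies \eqref{um}. Take distinct $\la,\la'\in\La$ and put $u=\la-\la'$. Using \eqref{rhohat} and the inequality $1-xy\leq(1-x)+(1-y)$ for $x,y\leq1$, we obtain
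$$
M^{-2}\leq\|e_\la-e_{\la'}\|^2=2\sum_mc_m\big(1-\cos(2\pi2^{-m}u)\widehat\rho_m(u)\big)\leq2\sigma_n(u)+2^{2-n}.
$$
So the hypothesis of \eqref{claim} holds for all large $n$. Lemma \ref{l1}, applied to the indicator of the support of $\widetilde\rho_{n+1}$, gives $c_{n+1}^{1/2}\leq Mc_{n+1}A_n$. Thus $1\leq M/n$ for all large $n$, which is absurd.
\end{proof}

Every function in this $L^2(\mu)$ has a Fourier series by \cite{KM}. However, any sequence of exponentials in which all functions can be expanded also admits a nontrivial series converging to zero.

\subsection{Bounded sets}

\begin{fed}
Given $S\subset(0,1)$, we say that $\W\subset\R^D$ is \textbf{built on $S$} if it agrees, up to a null set, with $\W_0\cup(S\times(0,1)^{D-1})$. Here $\W_0$ is a finite union of boxes disjoint from $U$, and it may be empty.
\end{fed}

\begin{teo}\label{main}
There is an open set $S\subset(0,1)$, a union of intervals accumulating only at the origin, with the following property. Let $\W\subset\R^D$ be built on $S$. For every $M$ there is $\delta>0$ such that
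$$
\mathcal D^+(\La)\leq|\W|-\delta
$$
whenever $\La\subset\R^D$ and $E(\La)$ is uniformly minimal in $L^2(\W)$ with constant $M$. Consequently, no such system $E(\La)$ is complete in $L^2(\W)$.
\end{teo}

The last assertion follows from the first one and Lemma \ref{density}. The theorem applies to $S$ itself, to $S\times(0,1)^{D-1}$, and to the simply connected plane domain $\big((0,1)\times(-1,0)\big)\cup\big(S\times(-1,1)\big)$.

\begin{cor}
If $\W$ is built on $S$ and $1\leq p\leq2$, then $L^p(\W)$ has no Schauder basis of exponentials with real frequencies.
\end{cor}

\begin{proof}
Such a basis would have a biorthogonal system bounded in $L^{p'}(\W)\subset L^2(\W)$, so it would be uniformly minimal in $L^2(\W)$. The proof of Lemma \ref{l1}, carried out in $L^{p'}$, gives $\|f\|_\W\leq C\sum|\pint{f,e_\la}|$ for $f\in C_c^\infty(\W)$. This is the only use of completeness in Lemma \ref{density}. Hence $\mathcal D^+(\La)\geq|\W|$, contrary to Theorem \ref{main}.
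\end{proof}

\begin{teo}\label{complex}
Let $\W=(-2,-1)\cup S\cup(1,2)$. There is no $\La\subset\C$ for which the system $\{e_\la/\|e_\la\|_\W\}_{\la\in\La}$ is complete and uniformly minimal in $L^2(\W)$. In particular, $L^2(\W)$ has no Schauder basis of exponentials with complex frequencies.
\end{teo}

\begin{rem}
Our arguments do not exclude complete minimal systems whose biorthogonal functions have unbounded norms. They also use the roughness of $\partial S$, and do not decide whether a disc has a Schauder basis of exponentials.
\end{rem}

\subsubsection{Proof of Theorem \ref{main}}

We begin with the kernel inequality, which holds for any $\W$. Call $(h,a,a')$ an \textbf{exchange} for $\W$ if $h\in\R^D$ and $a,a'$ are bounded open sets such that, up to null sets,
$$
a\subset(\W+h)\setminus\W,\qquad a'\subset\W\setminus(\W+h).
$$
Its \textbf{weight} is $w=|a|+|a'|-|(\W+h)\setminus\W|$.

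\begin{pro}\label{exchange}
Let $R$ tend to infinity along a sequence. Let $F_R$ be finite subsets of $\{\la:\operatorname{Re}\la\in Q_R,\ |\operatorname{Im}\la|\leq Y\}$ with $\#F_R/R^D\to\theta<\infty$. Assume that the systems $E(F_R)$ satisfy \eqref{um} in $L^2(\W)$, with $M$ and $Y$ independent of $R$. Then, for every exchange $(h,a,a')$ of weight $w$,
$$
\liminf_{R\to\infty}\frac1{R^D}\Big(\iint_{a\times a'}|k_{F_R}|^2+\iint_{(a'-h)\times(a-h)}|k_{F_R}|^2\Big)\geq\theta-|\W|+w.
$$
\end{pro}

\begin{proof}
Write $F=F_R$ and $k=k_{F}$. Constants below do not depend on $R$. Apply \eqref{um} to $p=\sum c_\la e_\la\in V_F$ and to $p(\cdot+h)$. This gives
\begin{equation}\label{crude}
\sum_{\la\in F}|c_\la|\leq CR^D\min\{\|p\|_\W,\|p\|_{\W+h}\}.
\end{equation}
In particular, $k(x,x)\leq CR^{2D}$ on any fixed bounded set.

The compact set $K=\big(\overline\W\cup(\overline\W+h)\big)\setminus(a\cup a')$ has measure $|\W|-w$. Up to null sets, it contains both $\W\setminus a'$ and $(\W+h)\setminus a$. Fix $\eps>0$ and take $W$ from Lemma \ref{rank}. For $\la\in F$ choose $v_\la\in W$ with $\|e_\la-v_\la\|_K\leq R^{-4D}$, and let
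$$
\mathcal N=\Big\{\sum c_\la e_\la\in V_F:\ \sum c_\la v_\la=0\Big\}.
$$
Its dimension $\nu$ is at least $\#F-(|\W|-w+\eps)R^D$. By \eqref{crude},
\begin{equation}\label{small}
\|q\|_K\leq\tau\min\{\|q\|_\W,\|q\|_{\W+h}\}\quad(q\in\mathcal N),\qquad\tau=CR^{-3D}.
\end{equation}

Choose a basis $q_1,\dots,q_\nu$ of $\mathcal N$ that is orthonormal in $L^2(\W)$ and orthogonal in $L^2(\W+h)$. Put $t_j=\|q_j\|_{\W+h}^2>0$. By \eqref{repro},
$$
q_j(x)=\int_{a'}q_j(y)k(x,y)\,dy+\int_{\W\setminus a'}q_j(y)k(x,y)\,dy.
$$
By Bessel's inequality in $L^2(\W)$, the squared moduli of the first terms add up to at most $\int_{a'}|k(x,y)|^2dy$. By \eqref{small}, each second term has modulus at most $\tau k(x,x)^{1/2}$. Also by \eqref{small}, $\|q_j\|_a^2\geq(1-\tau^2)t_j$. Since $\nu\tau^2R^{2D}\to0$, integration over $x\in a$ yields
$$
(1-\tau^2)\sum_jt_j\leq2\iint_{a\times a'}|k|^2+o(1).
$$

Now interchange $\W$ with $\W+h$, and $a$ with $a'$. The orthonormal system becomes $\{t_j^{-1/2}q_j\}$ and the kernel becomes $k(x-h,y-h)$. The same argument yields
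$$
(1-\tau^2)\sum_jt_j^{-1}\leq2\iint_{(a'-h)\times(a-h)}|k|^2+o(1).
$$
Add the two inequalities and use $t_j+t_j^{-1}\geq2$. The two integrals then add up to at least $(1-\tau^2)\nu-o(1)$. Since $\eps$ is arbitrary, the result follows.
\end{proof}

Next we produce many exchanges with disjoint products, first in a cyclic group.

\begin{lem}\label{simplex}
There is $c_0>0$ with the following property. For every $d\geq2$ there exist $N$, a set $X\subset\Z_N$, disjoint sets $O_1,\dots,O_d\subset\Z_N$, and disjoint sets $I_1,\dots,I_d\subset X$. Moreover, for each ordered pair $i\neq j$ there exist $h_{ij}\in\Z_N$ and sets
$$
A_{ij}\subset(X+h_{ij})\setminus X,\qquad A'_{ij}\subset X\setminus(X+h_{ij}),
$$
such that
\begin{equation}\label{where}
A_{ij}\subset O_j,\quad A'_{ij}\subset I_i,\quad A'_{ij}-h_{ij}\subset O_i,\quad A_{ij}-h_{ij}\subset I_j,
\end{equation}
and
\begin{equation}\label{gain}
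\sum_{i\neq j}\Big(\#A_{ij}+\#A'_{ij}-\#\big((X+h_{ij})\setminus X\big)\Big)\geq c_0\,dN.
\end{equation}
\end{lem}

\begin{proof}
Put $L=10d^2$. Among the points $x\in\Z^d$ with $\sum x_m=L$, consider the sets
\begin{align*}
\Delta&=\{x_m\geq0\text{ for all }m\},&
\Delta_j&=\{x\in\Delta:\ x_j=0\},\\
\Delta_j^\circ&=\{x_j=0,\ x_m\geq1\text{ for }m\neq j\},&
\Delta_j^-&=\{x_j=-1,\ x_m\geq0\text{ for }m\neq j\}.
\end{align*}
Let $T=\Delta\cup\bigcup_j\Delta_j^-$. The $2d$ sets $\Delta_j^\circ$, $\Delta_j^-$ are pairwise disjoint. Since $\#\Delta=\binom{L+d-1}{d-1}$, we have
$$
\#\Delta_j=\frac{d-1}{L+d-1}\#\Delta,\quad\#\Delta_j^-=\frac{d-1}{L+1}\#\Delta,\quad
\#\Delta_j^\circ\geq\Big(1-\frac{(d-1)(d-2)}{L+d-2}\Big)\#\Delta_j.
$$
Thus $\#T\leq1.1\,\#\Delta$ and $\#\Delta_j^\circ\geq0.9\,\#\Delta_j$. Let $u_{ij}$ be the vector with $1$ in position $i$, $-1$ in position $j$, and zeros elsewhere. Then
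\begin{equation}\label{facets}
(\Delta+u_{ij})\setminus\Delta=\Delta_j+u_{ij}\subset\Delta_j^-,\qquad\Delta_i-u_{ij}\subset\Delta_i^-.
\end{equation}

Let $N=(L+3)^d$. The homomorphism $\pi:\Z^d\to\Z_N$ given by $\pi(x)=\sum x_m(L+3)^{m-1}$ is injective on $T$. Choose $Z\subset\Z_N$ at random, including each point independently with probability $p=1/(10\,\#T)$. Define
$$
X=Z+\pi(\Delta),\qquad h_{ij}=\pi(u_{ij}).
$$
We say that $y\in\Z_N$ has \emph{label} $x$ if $x$ is the only element of $T$ with $y-\pi(x)\in Z$. A labelled point belongs to $X$ exactly when its label belongs to $\Delta$. Let $O_j$ and $I_j$ be the sets of points with label in $\Delta_j^-$ and in $\Delta_j^\circ$, respectively.

Fix $i\neq j$ and write $h=h_{ij}$, $u=u_{ij}$. Among the points $y$ such that both $y$ and $y-h$ are labelled, let $A_{ij}$ consist of those with $y-h\in I_j$, and let $A'_{ij}$ consist of those with $y\in I_i$.

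If $y\in A_{ij}$ and $y-h$ has label $x$, then $x+u\in\Delta_j^-\subset T$ by \eqref{facets}, so $x+u$ is the label of $y$. If $y\in A'_{ij}$ has label $x$, then in the same way $y-h$ has label $x-u\in\Delta_i^-$. This proves \eqref{where} and the two inclusions preceding it.

Fix $y$ and $x\in\Delta_j^\circ$. The point $y-h-\pi(x)$ belongs to $Z$ with probability $p$. If it does, then $y$ and $y-h$ are both labelled, unless $Z$ contains one of at most $2\,\#T$ other points. The resulting events are disjoint for different $x$. Hence
$$
\mathbb E\,\#A_{ij}\geq Np\,(1-2p\,\#T)\,\#\Delta_j^\circ\geq0.72\,Np\,\#\Delta_1,
$$
and the same bound holds for $A'_{ij}$. By \eqref{facets}, $(X+h)\setminus X\subset Z+\pi(\Delta_j+u)$, so this set has expected size at most $Np\,\#\Delta_1$. Finally, $p\,\#\Delta_1\geq(d-1)/(121d^2)$. The left side of \eqref{gain} therefore has expectation at least
$$
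0.44\,\frac{d(d-1)^2}{121d^2}\,N\geq\frac{dN}{2000}.
$$
Some choice of $Z$ attains this bound.
\end{proof}

We now define $S$. For $r\geq1$ let
$$
\ell_r=2^{-5^r},\qquad J_r=(\ell_r,2\ell_r),\qquad d_r=\ell_r^{-2}.
$$
Let $N_r$ and $X_r$ be given by Lemma \ref{simplex} with $d=d_r$. Choose integers $P_r$ inductively, so large that
\begin{equation}\label{periods}
d_r^2\,\frac{\ell_r}{P_r}\Big(1+\sum_{m<r}N_mP_m\Big)\leq1.
\end{equation}
Put $b_r=\ell_r/(N_rP_r)$. For $A\subset\Z_{N_r}$, let $[A]$ be the union of the intervals $(nb_r,(n+1)b_r)\subset J_r$ with $n\bmod N_r\in A$. Then $|[A]|=\ell_r\,\#A/N_r$. We set
$$
S_r=[X_r],\qquad S=\bigcup_{r\geq1}S_r.
$$

\begin{lem}\label{many}
Let $\W$ be built on $S$. For each $r$ there are $d_r(d_r-1)$ exchanges $(h,a,a')$ for $\W$ with the following properties.
\begin{enumerate}
\item[i.)] The products $a\times a'$ are pairwise disjoint and lie in $U\times\W$, up to null sets. The same is true of the products $(a'-h)\times(a-h)$.
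\item[ii.)] The sum $w_r$ of their weights tends to infinity with $r$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose first that $D=1$. For $i\neq j$, let $h$ be $b_r$ times the representative of $h_{ij}$ in $\{0,\dots,N_r-1\}$, so that $0\leq h<\ell_r/P_r$. Put
$$
a=[A_{ij}]\cap(J_r+h),\qquad a'=[A'_{ij}]\cap(J_r+h).
$$
If $y$ belongs to one of these sets, then $y$ and $y-h$ lie in $J_r$, where $\W$ agrees with $S_r$. So $(h,a,a')$ is an exchange. By \eqref{where},
$$
a\times a'\subset[O_j]\times[I_i],\qquad(a'-h)\times(a-h)\subset[O_i]\times[I_j],
$$
which proves (i).

We have $|a|+|a'|\geq\ell_r(\#A_{ij}+\#A'_{ij})/N_r-2h$. To bound $|(\W+h)\setminus\W|$, we treat the parts of $\W$ separately.
\begin{itemize}
\item The part $S_r$ contributes at most $\ell_r\,\#((X_r+h_{ij})\setminus X_r)/N_r+h$.
\item A part $S_m$ with $m<r$ consists of at most $N_mP_m$ intervals, so it contributes at most $N_mP_mh$.
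\item The parts $S_m$ with $m>r$ have total measure at most $2\ell_r^5$.
\item The part $\W_0$ contributes at most $C(\W_0)h$.
\end{itemize}
Sum over the fewer than $d_r^2=\ell_r^{-4}$ pairs, and use \eqref{gain} and \eqref{periods}. We get
$$
w_r\geq c_0d_r\ell_r-C=c_0\ell_r^{-1}-C,
$$
with $C$ independent of $r$. This proves (ii).

If $D>1$, multiply $a$ and $a'$ by $(0,1)^{D-1}$ and translate in the first coordinate. The estimates are unchanged.
\end{proof}

Let $F_R$ be as in Proposition \ref{exchange}. Apply that proposition to each exchange of Lemma \ref{many} and add the results. By (i) and \eqref{repro}, the sum of all the integrals is at most $2\iint_{U\times\W}|k_{F_R}|^2=2\int_Uk_{F_R}(x,x)\,dx$. Thus, for every $r$,
\begin{equation}\label{key}
w_r-d_r(d_r-1)\big(|\W|-\theta\big)\leq2\limsup_{R\to\infty}\frac1{R^D}\int_Uk_{F_R}(x,x)\,dx.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
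Let $E(\La)$ satisfy \eqref{um} in $L^2(\W)$, and put $\theta=\mathcal D^+(\La)$. Recall that $\theta\leq\theta_0$ for some $\theta_0=\theta_0(M,\W)$. Choose a sequence $R\to\infty$ and points $t_R$ such that the sets $F_R=(\La-t_R)\cap Q_R$ satisfy $\#F_R/R^D\to\theta$. Translating the frequencies preserves \eqref{um} and \eqref{bessel}. So \eqref{trace} and \eqref{key} give
$$
w_r-d_r(d_r-1)(|\W|-\theta)\leq2BM^2\theta_0.
$$
Take $r$, depending only on $M$ and $\W$, with $w_r\geq2BM^2\theta_0+1$. Then $|\W|-\theta\geq d_r^{-2}$.
\end{proof}

\subsubsection{Proof of Theorem \ref{complex}}

Write $\la=\xi+i\eta$ and $u_\la=e_\la/\|e_\la\|_\W$, and note that
\begin{equation}\label{norm}
\|e_\la\|_\W\asymp e^{4\pi|\eta|}(1+|\eta|)^{-1/2}.
\end{equation}
Suppose that $\{u_\la\}_{\la\in\La}$ is complete and uniformly minimal with constant $M$.

Let $x_0=\pm2$ be an endpoint at which $|e_\la|$ is largest. For $|z|\leq(1+|\eta|)/2$, the function $u_\la(x)e_z(x-x_0)$ is a multiple of $e_{\la+z}$. Its squared distance to $u_\la$ is at most
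$$
C\int_0^4(1+|\eta|)e^{-4\pi|\eta|t}\,|z|^2t^2e^{4\pi|z|t}\,dt\leq\frac{C'|z|^2}{(1+|\eta|)^2}.
$$
Uniform minimality therefore gives $|\la-\la'|\geq c(1+|\operatorname{Im}\la|)$ for distinct points of $\La$. Let $\Sigma_R=\{|\xi|\leq R/2,\ |\eta|\leq R/2\}$. Counting in dyadic horizontal strips, we find for $R,Y\geq1$ that $\Sigma_R$ contains at most $C_1R$ points of $\La$, and that at most $C_1R/Y$ of them have $|\eta|>Y$.

Let $\fii\in C_c^\infty(\W)$. Its support lies in $[-b,b]$ for some $b<2$, so the Paley--Wiener estimates and \eqref{norm} give
$$
|\pint{\fii e_t,u_\la}|\leq C_n(1+|\la-t|)^{-n}\qquad(t\in\R,\ n\geq1).
$$
Hence the proofs of Lemmas \ref{l1} and \ref{density} apply to $\{u_\la\}$, with $\Sigma_R$ in place of $Q_R$. They give $\#(\La\cap\Sigma_R)\geq(|\W|-o(1))R$.

Next, take a smooth function $\psi\geq1_U$ supported in $(-3/2,3/2)$. The same estimates give
$$
\Big|\int\psi\,u_\la\overline{u_{\la'}}\,dx\Big|\leq Ce^{-|\eta|-|\eta'|}(1+|\xi-\xi'|)^{-2}.
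$$
By the separation of $\La$ and Schur's test, $\{u_\la\}$ satisfies \eqref{bessel} with some constant $B$. Computing with the coefficients relative to $\{u_\la\}$, we obtain \eqref{trace} for every finite $F\subset\La$.

Fix $Y\geq1$ and let $F_R=\{\la\in\La\cap\Sigma_R:|\eta|\leq Y\}$. Along a subsequence, $\#F_R/R$ converges to some $\theta$ with $|\W|-C_1/Y\leq\theta\leq C_1$. The norms \eqref{norm} are bounded below, so the hypotheses of Proposition \ref{exchange} hold. By \eqref{key} and \eqref{trace},
$$
w_r-C_1d_r^2/Y\leq2BM^2C_1.
$$
The constants $B$, $M$ and $C_1$ do not depend on $Y$ or $r$. Letting first $Y$ and then $r$ tend to infinity, we reach a contradiction. \qed

\begin{thebibliography}{99}

\bibitem{AAC} E. Agora, J. Antezana, C. Cabrelli, \emph{Multi-tiling sets, Riesz bases, and sampling near the critical density in LCA groups}, Adv. Math. 285 (2015).

\bibitem{AG} J. Antezana, M. G. Garc\'ia, \emph{Model subspaces techniques to study Fourier expansions in $L^2$ spaces associated to singular measures}, arXiv:1907.08876.

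\bibitem{DLT} J. de Dios Pont, L. Liehr, M. A. Taylor, \emph{Cantor measures with odd base do not admit Fourier frames}, arXiv:2607.08656.

\bibitem{FSW} X.-Y. Fu, Z.-J. Song, W.-J. Wang, \emph{A Walsh-quotient obstruction for Fourier frames on odd reciprocal-power Bernoulli convolutions}, arXiv:2607.10547.

\bibitem{GL} S. Grepstad, N. Lev, \emph{Multi-tiling and Riesz bases}, Adv. Math. 252 (2014).

\bibitem{HW} J. E. Herr, E. S. Weber, \emph{Fourier series for singular measures}, Axioms 6 (2017).

\bibitem{JP} P. E. T. Jorgensen, S. Pedersen, \emph{Dense analytic subspaces in fractal $L^2$-spaces}, J. Anal. Math. 75 (1998).

\bibitem{KN} G. Kozma, S. Nitzan, \emph{Combining Riesz bases}, Invent. Math. 199 (2015).

\bibitem{KNO} G. Kozma, S. Nitzan, A. Olevskii, \emph{A set with no Riesz basis of exponentials}, Rev. Mat. Iberoam. 39 (2023).

\bibitem{KM} S. Kwapie\'n, J. Mycielski, \emph{On the Kaczmarz algorithm of approximation in infinite-dimensional spaces}, Studia Math. 148 (2001).

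\bibitem{L} H. J. Landau, \emph{Necessary density conditions for sampling and interpolation of certain entire functions}, Acta Math. 117 (1967).

\bibitem{NOU} S. Nitzan, A. Olevskii, A. Ulanovskii, \emph{Exponential frames on unbounded sets}, Proc. Amer. Math. Soc. 144 (2016).

\bibitem{OU} A. Olevskii, A. Ulanovskii, \emph{Functions with Disconnected Spectrum}, University Lecture Series 65, Amer. Math. Soc., 2016.

\end{thebibliography}

\end{document}
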